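\documentclass[letterpaper, 10 pt, conference]{ieeeconf}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\ket}[1]{\left|#1\right\rangle}
\newcommand{\opt}{\operatorname{opt}}
\newcommand{\osc}{\operatorname{osc}}
\newenvironment{prf}{\par\noindent\emph{Proof.}\ }{\hfill$\square$\par\smallskip}

\title{\LARGE \bf A quantum candidate-list method for quadratic binary optimization below the Grover bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we give a bounded-error quantum algorithm that finds an exact optimum of any quadratic unconstrained binary optimization (QUBO) problem with $n$ variables in $O^*(2^{0.4476n})$ time. No assumption is made on the eigengap, the density of states, the interaction graph, or the size of the coefficients. To our knowledge, this is the first worst-case improvement of the exponent $1/2$ of Grover's search for this problem. If the eigengap is at least $1/poly(n)$, or the coefficients are small integers, the time drops to $O(2^{0.4422n})$. The algorithm uses polynomially many qubits and an exponentially large classical memory that is read in superposition. It rests on a table of size $O^*(3^k)$ which, for an arbitrary function of $k$ bits, gives the maximum under any added linear field after inspecting only $O^*((3/2)^k)$ candidates. The same table yields a deterministic classical algorithm with $O^*(2^{0.8282n})$ time for arbitrary coefficients. We also apply it to spin Hamiltonians and to the quadratic assignment problem.
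\end{abstract}

\section{Introduction}
Quantum maximum finding \cite{grover,durr} solves an optimization problem over $n$ bits in $O^*(2^{n/2})$ time, where $O^*$ hides factors polynomial in the number of variables and in the bit length of the numbers. For QUBO, Daskin \cite{daskin} has proposed a quantum shifted power method that converges in $poly(n)$ iterations when the eigengap is $1/poly(n)$. However, this count is conditioned on the outcome of a measurement in every iteration. Once the probability of these outcomes is included, the method is no faster than search (see Sec.~\ref{SecEigen}).

Running times $2^{(1/2-c)n}$ have since been proved for short-path algorithms \cite{hastings,dalzell,chakrabarti}, and have been improved by conditioning-and-search \cite{legalltamaki} and by tilted walks \cite{ozgul}. In these results $c$ depends on properties of the instance, such as the number of nearly optimal solutions or the size of the optimum relative to the total weight, and it is not bounded away from zero over all QUBO instances. Much faster algorithms exist for sparse instances (e.g.\ \cite{verclytte}). A recent preprint \cite{ring} announces a refutation of the counting exponential time hypothesis; its bound for weighted Max-Cut is measured in the number of edges, which can be quadratic in $n$.

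For dense instances, the classical approach is Williams' reduction to triangle finding in a graph with $N=O(2^{n/3})$ vertices \cite{williams}. For small integer coefficients it takes $2^{\omega n/3+o(n)}$ time, which is $2^{0.75n+o(n)}$ with the recently announced bound $\omega\le 9/4$ on the matrix multiplication exponent \cite{omega}. Large coefficients require a minimum-weight triangle. Alman and Vassilevska Williams \cite{alman} have recently found one in $O(N^{2.9983})$ time up to logarithmic factors, which gives $O(2^{0.9995n})$ for $O(n)$-bit coefficients; see \cite{majdoddin,saha} for refinements. Grover's search over the triangles only returns the bound $2^{n/2}$, and better quantum bounds for triangle finding such as \cite{legall} count queries rather than time.

In this paper, we prove the following worst-case bounds for QUBO (Theorem~\ref{ThmMain}):
\begin{center}
\begin{tabular}{lll}
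\hline
Algorithm & Coefficients & Time\\
\hline
quantum & arbitrary integers & $O^*(2^{0.4476n})$\\
quantum & integers of size $2^{o(n)}$ & $O(2^{0.4422n})$\\
deterministic & arbitrary integers & $O^*(2^{0.8282n})$\\
\hline
\end{tabular}
\end{center}
The second line covers the polynomial eigengap considered in \cite{daskin}. To match the third line through Williams' reduction, one would need a minimum-weight triangle in about $N^{2.485}$ time.

As in the quantum dynamic programming of Ambainis et al.\ \cite{ambainis}, we first fill a table and then read it in superposition during a search. The table is built from several known ideas. A vertex of a Minkowski sum splits uniquely into vertices of the summands, a fact that underlies mixed subdivisions \cite{huber}; a related parity argument bounds the number of Voronoi-relevant vectors of a lattice \cite{micciancio}. The cells of a power diagram can be balanced by additive weights \cite{aurenhammer}, and such weights can be computed by an auction with scaling \cite{bertsekas}. Locating a point through a hierarchy of subdivisions goes back to Kirkpatrick \cite{kirkpatrick}. Our contribution is to combine these so that each cell of one level has only $O^*((3/2)^k)$ candidates in the next level, for every function on $\{0,1\}^k$.

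Sec.~II describes the method, first classically and then on a quantum computer, and analyzes its cost. Sec.~III applies it to QUBO, to groundstates, and to the quadratic assignment problem.

\section{Candidate-list method}
We are given the table of a function $g:\{0,1\}^k\to\mathbb Z$. After preprocessing it, we want to answer queries of the form
\begin{equation}
\label{EqQuery}
\max_{z\in\{0,1\}^k}\ g(z)+\ell\cdot z ,
\end{equation}
where the field $\ell\in\mathbb Z^k$ is not known in advance. Strings shorter than $k$ are padded with zeros. For a function $h$ on $\{0,1\}^i$, we write $\osc(h)=\max h-\min h$, and $\opt(h,\ell)$ denotes the lexicographically largest maximizer of $h(z)+\ell\cdot z$.

The preprocessing produces functions $h_i:\{0,1\}^i\to\mathbb Z$ with $h_k=g$, and a list $L_i(a)\subseteq\{0,1\}^i$ for each $a\in\{0,1\}^{i-1}$. They will satisfy
\begin{equation}
\label{EqChain}
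\opt(h_i,\ell)\in L_i\big(\opt(h_{i-1},\ell)\big)\quad\text{for all }\ell .
\end{equation}
A query is then answered by the following steps:
\begin{enumerate}
\item Let $z_0$ be the empty string.
\item For $i=1,\dots,k$, let $z_i$ be the lexicographically largest maximizer of $h_i(z)+\ell\cdot z$ over $z\in L_i(z_{i-1})$.
\end{enumerate}
By Eq.~\eqref{EqChain} and induction, $z_i=\opt(h_i,\ell)$. Thus $z_k$ solves Eq.~\eqref{EqQuery}, at a cost set by the lengths of the lists.

To construct one level, fix $0\le j<i\le k$ and a function $h$ on $Z=\{0,1\}^i$. Until Sec.~\ref{SecSmall} we only need $j=i-1$. We call the elements of $A=\{0,1\}^j$ \emph{anchors}, and the elements of $S=\{a+z:a\in A,\ z\in Z\}$ \emph{sums}. The addition is over the integers, so $|S|=3^j2^{i-j}$. For $s\in S$, let
\[
N(s)=\{a\in A: s-a\in Z\},\qquad d(s)=|N(s)| .
\]
Given \emph{prices} $p:A\to\mathbb R$, an anchor $a\in N(s)$ is called \emph{$\epsilon$-best for $s$} if
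\begin{equation}
\label{EqBest}
h(s-a)-p(a)\ \ge\ h(s-a')-p(a')-\epsilon
\end{equation}
for all $a'\in N(s)$. It is called \emph{best} if this holds with $\epsilon=0$. Although this notion does not involve $\ell$, it locates the optimum for every $\ell$.

\begin{lemma}
\label{LemLocate}
Assign to each sum $s$ a best anchor $\sigma(s)$, and let $L(a)=\{s-a:\sigma(s)=a\}$. Then $\opt(h,\ell)\in L(\opt(-p,\ell))$ for all $\ell$.
\end{lemma}
\begin{prf}
Let $z=\opt(h,\ell)$, $a=\opt(-p,\ell)$ and $s=a+z$. Put $a'=\sigma(s)$ and $z'=s-a'$. Since $a'$ is best, $h(z')-p(a')\ge h(z)-p(a)$. Adding $\ell\cdot s$ to both sides gives
\begin{multline*}
[h(z')+\ell\cdot z']+[-p(a')+\ell\cdot a']\\
\ge[h(z)+\ell\cdot z]+[-p(a)+\ell\cdot a].
\end{multline*}
Each bracket on the right is a maximum, so $z'$ and $a'$ are maximizers too. Hence $z'\le z$ and $a'\le a$ in the lexicographic order of integer vectors. This order is preserved by addition, and $a'+z'=a+z$. Therefore $a'=a$ and $z\in L(a)$.
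\end{prf}

The lists have $|S|$ entries in total, so their average length is $2^{i-j}(3/2)^j$. A particular query might still select a very long list. However, Lemma~\ref{LemLocate} holds for \emph{any} prices, and we use this freedom to make all the lists short.

\subsection{Balancing the lists}
If $a$ and $z$ differ in $r$ of the first $j$ positions, then $d(a+z)=2^r$. Summing over $z$ one position at a time gives, for every anchor $a$ and every $\theta\in[0,1]$,
\begin{equation}
\label{EqLambda}
\sum_{s:\,a\in N(s)}d(s)^{\theta-1}=2^{i-j}\big(1+2^{\theta-1}\big)^j=:\lambda_\theta .
\end{equation}
In particular, $\lambda_0$ is the average list length. We also have $d(s)^\theta\le2^{\theta j}\le\lambda_\theta$.

We call the computation of a best anchor for one sum $s$ a \emph{bid}, with ties broken lexicographically. A bid costs $O^*(d(s)^\theta)$ time, where $\theta=1$ classically and $\theta=1/2$ with quantum search. To control the list lengths and the cost of the bids together, we give each sum the weight
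\begin{equation}
\label{EqWeight}
w(s)=\frac12\left(\frac1{\lambda_0}+\frac{d(s)^\theta}{\lambda_\theta}\right)\in(0,1].
\end{equation}
These numbers lie in $\mathbb Q(\sqrt2)$ and can be handled exactly. By Eq.~\eqref{EqLambda}, if every sum splits its weight equally over $N(s)$, then every anchor receives total weight exactly $1$.

Let $h$ be integer valued, let $R\ge1$ be a power of two with $\osc(h)\le R$, and put $T=k+\log_2R$. Starting from $p=0$, we run the phases $t=1,\dots,T$ with step sizes $\epsilon_t=R2^{-t}$. Each anchor has a first-in first-out queue and a counter. A phase inherits the prices, and begins with empty queues, zero counters, and all sums unassigned. While some sum $s$ is unassigned, the following iteration is performed:
\begin{enumerate}
\item Find a best anchor $a$ for $s$. Append $s$ to the queue of $a$ and add $w(s)$ to its counter.
\item While the weight of this queue exceeds $2t+1$, remove its oldest sum, which becomes unassigned.
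\item If the counter of $a$ exceeds $2t+1$, reset it to zero and raise $p(a)$ by $\epsilon_t$.
\end{enumerate}
The capacity $2t+1$ grows from phase to phase. This slack is what limits the number of iterations.

\begin{lemma}
\label{LemBalance}
The procedure terminates, and the total of $d(s)^\theta$ over all bids is $O(kT^3|A|\lambda_\theta)$. Every final queue contains at most $(4T+2)\lambda_0$ sums. The final prices can be rounded, in $O^*(|A|)$ time, to integers in $[0,12kR]$ for which every sum is in the queue of a best anchor.
\end{lemma}
\begin{prf}
\emph{Invariants.} The following hold after each iteration of phase $t$.

(a) Every queue has weight at most $2t+1$. If $p(a)$ has been raised in this phase, the queue of $a$ has weight more than $2t$. Indeed, such an anchor has received more than $2t+1$, so a removal has occurred. Only removals reduce the weight, and each of them leaves more than $2t$ because $w\le1$.

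(b) If $s$ is in the queue of $a$, then $a$ is $\epsilon_t$-best for $s$. Indeed, $a$ was best when $s$ entered, and prices never fall. Between two raises of $p(a)$, weight more than $2t+1$ enters the queue, and this pushes out all earlier sums. So $p(a)$ has been raised at most once since $s$ entered.

\emph{Number of raises.} Let $p'$ be the prices at the start of phase $t$. As a reference assignment, take the final queues of phase $t-1$ if $t>1$, and the equal splitting if $t=1$. In both cases each anchor holds weight at most $2t-1$, and sums only use anchors that are $2\epsilon_t$-best under $p'$. For $t=1$ the latter holds because $p'=0$ and $2\epsilon_1=R$.

Consider the state after any iteration. Let $\Delta(a)=(p(a)-p'(a))/\epsilon_t$ and $A_r=\{a:\Delta(a)\ge r\}$. Suppose that $s$ is now in the queue of $a$ and uses $a'$ in the reference assignment. Then
\begin{align*}
h(s-a)-p(a)&\ge h(s-a')-p(a')-\epsilon_t,\\
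h(s-a')-p'(a')&\ge h(s-a)-p'(a)-2\epsilon_t .
\end{align*}
Adding these gives $\Delta(a')\ge\Delta(a)-3$. Hence all the weight now held by $A_r$ is held by $A_{r-3}$ in the reference assignment. By (a),
\[
2t\,|A_r|\le(2t-1)\,|A_{r-3}|\qquad(r\ge1).
\]
It follows that $|A_{6tk}|\le(1-\frac1{2t})^{2tk}|A|\le e^{-k}2^k<1$. So every price is raised fewer than $6tk$ times in phase $t$.

\emph{Cost and lengths.} A counter never exceeds $2t+2$. Thus each anchor receives bids of total weight at most $6tk(2t+2)$ in phase $t$. Since $1\le d(s)^\theta\le2\lambda_\theta w(s)$, this proves termination and the bound on the bids. Since $w(s)\ge1/(2\lambda_0)$, the bound on the queues follows from (a). The final prices are less than $\sum_{t\ge1}6tkR2^{-t}=12kR$.

\emph{Rounding.} All prices are multiples of $\epsilon=\epsilon_T=2^{-k}$, and $|A|<2^k$. So there is a multiple $\eta\in[0,1)$ of $\epsilon$ such that no $p(a)+\eta$ has fractional part $1-\epsilon$. It can be found by sorting the fractional parts. Put $\hat p(a)=\lfloor p(a)+\eta\rfloor$. If $s$ is in the queue of $a$ and $a'\in N(s)$, then (b) gives $p(a)\le p(a')+c+\epsilon$ with the integer $c=h(s-a)-h(s-a')$. Therefore
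\[
\hat p(a)\le\lfloor p(a')+\eta+\epsilon\rfloor+c=\hat p(a')+c ,
\]
which says that $a$ is best for $s$ under $\hat p$.
\end{prf}

We apply this for $i=k,k-1,\dots,1$ with $j=i-1$ and $h=h_i$. The final queues define $\sigma$ and hence the lists $L_i$, and we set $h_{i-1}=-\hat p$. Lemma~\ref{LemLocate} then gives Eq.~\eqref{EqChain}. The bound $R$ grows by a factor of at most $24k$ per level, so the bit lengths grow by only $O(k\log k)$ in total. The bookkeeping takes amortized polynomial time per bid. Thus every list has length $O^*((3/2)^k)$, and level $i$ is built in time
\begin{equation}
\label{EqLevel}
O^*(|A|\lambda_\theta)=O^*\big((2+2^\theta)^i\big).
\end{equation}

\subsection{Quantum version}
\label{SecQuantum}
We use quantum circuits with a quantum random access memory (QRAM). Its contents are classical and are written classically. A read $\ket{u}\ket{b}\mapsto\ket{u}\ket{b\oplus M_u}$ of the memory $M$ can be applied in superposition, at a cost polylogarithmic in the memory size.

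The only quantum subroutine is maximum finding. The largest of $N$ keys of $b$ bits can be found with error probability $\delta$ by using $\sqrt N\,poly(b,\log N,\log\frac1\delta)$ gates and key evaluations \cite{durr}. We implement it by bisection on the key, where each step is a Grover search with an unknown number of solutions \cite{boyer}. In this form it needs only polynomially many measurements and random bits. Appending the candidate string to its value makes the key break ties lexicographically. We always take $\delta=2^{-poly}$, small enough that the total error over all calls is negligible.

In the preprocessing, $h$ and the current prices are kept in the QRAM. A bid is one maximum finding over $N(s)$, whose elements are indexed by their bits in the positions $m\le j$ with $s_m=1$. The result is measured, and the queues and prices are updated classically. This realizes $\theta=1/2$ in Eq.~\eqref{EqLevel}.

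For the queries, we pad the lists of each level to a common length with the zero string, which preserves Eq.~\eqref{EqChain}. A query consists of $k$ maximum findings. They are run one after another, so their costs add. We have proved the following.

\begin{theorem}
\label{ThmTable}
For every $g:\{0,1\}^k\to\mathbb Z$ there is a table of size $O^*(3^k)$ from which $\opt(g,\ell)$ is obtained for any $\ell$ in deterministic time $O^*((3/2)^k)$, or in quantum time $O^*((3/2)^{k/2})$. The table is built in deterministic time $O^*(4^k)$, or in quantum time $O^*((2+\sqrt2)^k)$. The quantum procedures have exponentially small error.
\end{theorem}

A query can also be made on a superposition of fields. We defer its measurements, copy the answer, and run the circuit backwards. Since the correct answer is unique, on inputs with clean work qubits this differs from the ideal map
\[
\ket{\ell}\ket{b}\mapsto\ket{\ell}\ket{b\oplus\opt(g,\ell)}
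\]
by $O(\sqrt\delta)$ in norm. Therefore $Q$ such calls change the final state of an outer algorithm by $O(Q\sqrt\delta)$, which is negligible for our choice of $\delta$.

\subsection{Number of qubits}
Each search uses polynomially many qubits, and only polynomially many measurements are deferred in a query. The work qubits are reused between queries. So, apart from the QRAM, the method needs a number of qubits that is polynomial in $k$ and the bit length, however many iterations are made. The QRAM holds $O^*(3^k)$ classical bits.

\subsection{Faster construction for small values}
\label{SecSmall}
If $g$ has a small range, all sums can bid at once through a convolution. For this we use a proportional allocation rule in the style of \cite{agrawal}, together with the isolation argument of \cite{mulmuley}.

\begin{lemma}
\label{LemSmall}
Let $g$ be integer valued with $\osc(g)\le2^{o(k)}$. In classical time $3^k2^{o(k)}$ one can build a table with lists of length $(3/2)^k2^{o(k)}$ and draw a random vector $\xi$, with the following property. For each fixed $\ell\in\mathbb Z^k$, a query that scans one list per level returns a maximizer in Eq.~\eqref{EqQuery} with probability at least $9/10$ over $\xi$.
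\end{lemma}
\begin{prf}
Let $B=10k^2(2k+1)$ and $M=kB+1$, and draw $\xi$ uniformly from $\{1,\dots,B\}^k$. We build the table for $Mg$, independently of $\xi$, and query it with $\tilde\ell=M\ell+\xi$. As $0\le\xi\cdot z<M$, a maximizer for this query is a maximizer in Eq.~\eqref{EqQuery}. We descend from dimension $k$ to $0$ in at most $\lceil\sqrt k\rceil$ levels with $i-j\le\lceil\sqrt k\rceil$. Thus $\lambda_0\le(3/2)^k2^{o(k)}$ on each level.

\emph{Prices.} For the function $h$ of a level and integer prices $p$, define
\begin{gather*}
\Phi(s)=\sum_{a\in N(s)}2^{h(s-a)-p(a)},\\
K(s,a)=\frac{2^{h(s-a)-p(a)}}{\Phi(s)},\qquad D(a)=\sum_{z\in Z}K(a+z,a).
\end{gather*}
Let $\tilde D(a)\in[D(a),2D(a)]$ be the value obtained when each $1/\Phi(s)$ is rounded up to a power of two. Put $\Gamma=\osc(h)+k+1$. Starting from $p=0$, we perform $2k\Gamma$ rounds. In each round we simultaneously raise by $1$ the price of every anchor with $\tilde D(a)>8\lambda_0$.

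A round multiplies each $\Phi(s)$ by a factor in $[\frac12,1]$. If $a$ is raised, then $D(a)>4\lambda_0$ before the round, and $D(a)$ is multiplied by a factor in $[\frac12,1]$. Otherwise $D(a)\le8\lambda_0$ before the round, and the factor is in $[1,2]$. Consequently, $D(a)\ge2\lambda_0$ at all times after $a$ is first raised, and $D(a)\le16\lambda_0$ at all times after the first round in which it is not raised.

At any time, let $A_r=\{a:p(a)\ge r\}$, and consider $\sum_{a\in A_r}D(a)$ for $r\ge1$. By Eq.~\eqref{EqLambda} with $\theta=0$, at most $\lambda_0|A_{r-\Gamma}|$ sums have $N(s)\subseteq A_{r-\Gamma}$. Each of them contributes at most $1$. Every other sum has an anchor of price below $r-\Gamma$, so $K(s,a)\le2^{-k-1}$ for $a\in A_r\cap N(s)$. These sums contribute at most $1/2\le\lambda_0/2$ per anchor. Hence
\[
2\lambda_0|A_r|\le\lambda_0|A_{r-\Gamma}|+\tfrac12\lambda_0|A_r| ,
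\]
that is, $|A_r|\le\frac23|A_{r-\Gamma}|$. This gives $|A_{2k\Gamma}|\le(4/9)^k2^k<1$. So no anchor is raised in all rounds, and $D(a)\le16\lambda_0$ for all $a$ at the end. The lists
\[
L(a)=\{z:K(a+z,a)>1/2\}
\]
therefore have at most $32\lambda_0$ elements. They are padded as before, and the function of the next level is $-p$.

\emph{Cost.} Since $\osc(p)\le2k(\osc(h)+k+1)$ and there are $O(\sqrt k)$ levels, $\Gamma=2^{o(k)}$ throughout. We may shift $h$ so that $\min h=0$. After scaling by powers of two, the terms of $\Phi$ and $\tilde D$ are then integers with $2^{o(k)}$ bits. If strings are read as numbers in base $3$, the addition $a+z$ has no carries. Thus $\Phi$ is a convolution, and $2^{p(a)}\tilde D(a)$ is a correlation, of sequences of length at most $3^k$. Fast integer multiplication computes both exactly in $3^k2^{o(k)}$ time.

To extract the lists, we compute for each position $m\le j$ the part of $\Phi(s)$ that comes from anchors with $a_m=1$. This is one more convolution per position. If some anchor has $K(s,a)>1/2$, then its $m$th bit is $1$ exactly when this part exceeds $\Phi(s)/2$. So each sum has a single candidate anchor, which is checked directly.

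\emph{Correctness.} Fix a level, a position $m\le j$, and all entries of $\xi$ except $\xi_m$. The maximum of $-p(a)+\tilde\ell\cdot a$ over $a_m=1$, minus its maximum over $a_m=0$, equals $\xi_m$ plus a fixed integer. It lies in $[-k,k]$ with probability at most $(2k+1)/B$. With probability at least $9/10$, this happens for no level and no position. In that case, the maximizing anchor $a$ of each level exceeds all other anchors by at least $k+1$.

Let $z$ be any maximizer of $h(z)+\tilde\ell\cdot z$, and let $s=a+z$. Adding $\tilde\ell\cdot s$ as in Lemma~\ref{LemLocate} shows that
\[
h(s-a')-p(a')\le h(z)-p(a)-(k+1)
\]
for every other $a'\in N(s)$. There are fewer than $2^k$ such anchors, so $K(s,a)\ge2/3$ and $z\in L(a)$. By induction over the levels, the query returns a maximizer.
\end{prf}

\section{Applications}

\subsection{Eigenpair estimation for diagonal operators}
\label{SecEigen}
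In \cite{daskin}, an objective $f$ is encoded in a unitary $U\ket x=e^{if(x)}\ket x$, and its extreme eigenpair is sought from the uniform superposition. One iteration applies $(I+U)/2$ or $(I-U)/2$, depending on a measurement. Both operators are diagonal, and
\[
\tfrac14|1+e^{if(x)}|^2+\tfrac14|1-e^{if(x)}|^2=1 .
\]
Hence, summed over all sequences of outcomes, the probability of finally reading a given $x$ remains $2^{-n}$. This holds for any eigengap and any number of iterations. A unique optimum therefore costs $\Omega(2^n)$ runs, or $\Omega(2^{n/2})$ with amplitude amplification. In the next two subsections, we obtain the same eigenpair with a smaller exponent by using the form of $f$.

\subsection{Unconstrained optimization}
Suppose that the variables split into $z\in\{0,1\}^k$ and a part $y$ that ranges over an efficiently indexed set of size $Y$. Suppose also that
\begin{equation}
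\label{EqSplit}
f(y,z)=u(y)+g(z)+\ell(y)\cdot z ,
\end{equation}
where $u$, $g$ and $\ell$ are integer valued and computable in polynomial time. We build the table of $g$ once. Then one query gives
\[
F(y)=\max_zf(y,z)=f\big(y,\opt(g,\ell(y))\big).
\]
We maximize $F$ by quantum maximum finding, with the queries made in superposition as in Sec.~\ref{SecQuantum}. One last query recovers $z$. By Theorem~\ref{ThmTable}, the total time is
\begin{equation}
\label{EqQuantumTime}
O^*\Big((2+\sqrt2)^k+\sqrt{Y(3/2)^k}\Big).
\end{equation}
Enumerating $y$ classically takes the deterministic time
\begin{equation}
\label{EqClassicalTime}
O^*\big(4^k+Y(3/2)^k\big).
\end{equation}

If $\osc(g)\le2^{o(k)}$, we can use Lemma~\ref{LemSmall} instead. Once $\xi$ is drawn, the query with lexicographic tie-breaking defines a function $z(y)$, and we maximize $f(y,z(y))$ in the same way. Fix in advance a $y^*$ that belongs to an optimal solution. With probability at least $9/10$, the pair $(y^*,z(y^*))$ is optimal. Errors at other values of $y$ do no harm, since they can only lower the objective. The quantum time becomes
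\begin{equation}
\label{EqSmallTime}
2^{o(k)}\,O^*\Big(3^k+\sqrt{Y(3/2)^k}\Big).
\end{equation}

\subsection{Quadratic unconstrained binary optimization}
A QUBO instance asks for the maximum, or after a change of sign the minimum, of
\begin{equation}
\label{EqQUBO}
f(x)=\sum_{j}c_jx_j+\sum_{j<m}q_{jm}x_jx_m,\qquad x\in\{0,1\}^n .
\end{equation}
Rational coefficients can be scaled to integers with a polynomial increase in length.

\begin{theorem}
\label{ThmMain}
For integer coefficients, an optimal solution of Eq.~\eqref{EqQUBO} can be found
\begin{enumerate}
\item in quantum time $O^*(2^{0.4476n})$;
\item in quantum time $O(2^{0.4422n})$, if the coefficients have absolute value $2^{o(n)}$;
\item in deterministic classical time $O^*(2^{0.8282n})$.
\end{enumerate}
The quantum algorithms use QRAM and polynomially many qubits, and succeed with probability at least $2/3$ on every instance.
\end{theorem}
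\begin{prf}
Let $z$ be the first $k$ variables and $y$ the others. A term that involves both parts is linear in $z$. So $f$ has the form of Eq.~\eqref{EqSplit}, and $Y(3/2)^k=2^n(3/4)^k$.

For 1), put $\beta=2+\sqrt2$ and $k=\lfloor n/\log_2(4\beta^2/3)\rfloor$. Both terms of Eq.~\eqref{EqQuantumTime} are then $O(2^{cn})$ with
\[
c=\frac{\ln\beta}{\ln(4\beta^2/3)}=0.44757\ldots
\]
For 2), take $k=\lfloor n/\log_212\rfloor$ in Eq.~\eqref{EqSmallTime}. The exponent is $\ln3/\ln12=0.44211\ldots$, and rounding it up absorbs the factor $2^{o(n)}$. For 3), take $k=\lfloor n/\log_2(16/3)\rfloor$ in Eq.~\eqref{EqClassicalTime}. The exponent is $\ln4/\ln(16/3)=0.82814\ldots$
\end{prf}

Parts 1) and 3) apply to weighted Max-Cut and weighted MAX-2-SAT, and part 2) to their unweighted versions. In part 1) the QRAM has $O^*(2^{0.4005n})$ bits. Any smaller $k$ gives the time $O^*(2^{n/2}(3/4)^{k/2})$ with $O^*(3^k)$ bits. Hence a QRAM of $2^{\kappa n}$ bits improves on Grover's exponent for every fixed $\kappa>0$.

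Part 2) also covers the setting of \cite{daskin}. There the values of $f$ are phases in a bounded interval, so the coefficients are $O(1)$. Suppose that the optimal value differs from all other values by at least a known $\gamma\ge1/poly(n)$. We multiply the coefficients by $\lceil2n^2/\gamma\rceil$ and round them to the nearest integers. The scaled gap is at least $2n^2$, while rounding changes each value by at most $n^2/2$. So every optimum of the rounded instance is an optimum of $f$, and the rounded coefficients are of polynomial size.

\subsection{Groundstates of spin Hamiltonians}
\label{SecSpin}
Substituting $1-2x_j$ for $\sigma_z^j$ turns the Ising Hamiltonian
\[
H=\sum_{j<m}J_{jm}\sigma_z^j\sigma_z^m+\sum_jb_j\sigma_z^j
\]
into Eq.~\eqref{EqQUBO} plus a constant. Thus Theorem~\ref{ThmMain} gives an exact groundstate for arbitrary rational couplings and fields, even when the groundstate is degenerate or the gap is exponentially small.

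The method extends to spins with a constant number $q$ of states and arbitrary diagonal pair interactions, that is, to weighted MAX-2-CSP. We encode the states by the unit vectors $V=\{e_1,\dots,e_q\}\subset\mathbb Z^q$, so that all single-spin terms are linear. We take $Z=V^i$ and $A=V^j$, padded with zero blocks. A block $e_u+e_v$ of a sum has two ordered decompositions if $u\ne v$, and one otherwise. So again $d(a+z)=2^r$, and Eq.~\eqref{EqLambda} holds with
\[
\lambda_\theta=q^{i-j}\big(1+(q-1)2^{\theta-1}\big)^j\ \ge\ d(s)^\theta .
\]
Lemma~\ref{LemLocate} is unchanged. The proof of Lemma~\ref{LemBalance} uses only Eq.~\eqref{EqLambda}, $w\le1$ and $|A|<2^k$, so it holds with $k\lceil\log_2q\rceil$ in place of $k$. The lists now have length $O^*(((q+1)/2)^k)$. They are built in classical time $O^*(q^{2k})$, or in quantum time $O^*(\beta_q^k)$ with $\beta_q=q+q(q-1)/\sqrt2$. Balancing the latter against the search time $\sqrt{q^{n-k}((q+1)/2)^k}$ gives the quantum time $O^*(q^{c_qn})$, where
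\begin{equation}
c_q=\frac{\ln\beta_q}{2\ln\beta_q+\ln\frac{2q}{q+1}}<\frac12\qquad(q\ge2).
\end{equation}

\subsection{Generalization to the quadratic assignment problem}
For integer matrices $[f_{ij}]$, $[d_{ij}]$ and $[b_{ij}]$ of order $n$, this problem asks for a permutation $\pi$ from facilities to locations that minimizes
\begin{equation}
\label{EqQAP}
\sum_{i,j}f_{ij}\,d_{\pi(i)\pi(j)}+\sum_ib_{i\pi(i)} .
\end{equation}
Maximum finding over all permutations takes $O^*(\sqrt{n!})$ time.

Let $k=\lfloor0.165n\rfloor$ and fix $k$ disjoint triples of facilities. A \emph{frame} gives each triple a set of three locations, with the sets pairwise disjoint. A permutation consists of a frame, a vector $z\in\{1,\dots,6\}^k$ that places each triple within its set, and a placement $y$ of the other facilities on the unused locations. For a fixed frame, a term of Eq.~\eqref{EqQAP} that depends on $y$ depends on at most one entry of $z$. So the objective has the form of Eq.~\eqref{EqSplit} in the encoding of Sec.~\ref{SecSpin} with $q=6$.

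There are at most $n^{3k}\le n^{0.495n}$ frames, and we build the tables of all of them classically in $n^{0.495n}\,O^*(36^k)$ time. We then search over the $n!/6^k$ pairs of a frame and a placement $y$, with queries of cost $O^*((7/2)^{k/2})$. Since $\sqrt{n!}\ge(n/e)^{n/2}$, the search dominates, and the total quantum time is
\begin{equation}
O^*\Big(\sqrt{n!\,(7/12)^k}\Big)\le O^*\big(0.957^n\sqrt{n!}\big).
\end{equation}

\section{Conclusion}
We have shown that any function of $k$ bits can be preprocessed so that its maximum under an arbitrary linear field is found among $O^*((3/2)^k)$ candidates. Combined with quantum search, this solves every QUBO instance in $O^*(2^{0.4476n})$ time, and instances with a polynomial eigengap in $O(2^{0.4422n})$ time. It also saves an exponential factor over Grover's search for $q$-state spins and for the quadratic assignment problem.

The running times remain exponential, and the speed-up over the best classical algorithms, including the one given here, is less than quadratic. The quantum algorithms also need an exponentially large QRAM, which is beyond present hardware. We leave open whether Grover's exponent can be improved on all instances without such a memory, and whether tables of size $2^{O(k)}$ allow a base smaller than $3/2$.

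\end{document}
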